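# Time-harmonic waves in heterogeneous media can be computed in almost linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that standard discretizations of the acoustic, elastic and Maxwell equations at wavenumber $k$, with $N=k^{d+o(1)}$ unknowns, can be solved to tolerance $\varepsilon$ in $(1+K)N^{1+o(1)}\log(2/\varepsilon)$ operations. Here $K$ is the stability constant, normalized to be of order one in free space. The medium need only be piecewise Lipschitz, so turning rays, caustics, reflecting interfaces, obstacles and corners are all allowed. The algorithm combines damped one-way wave equations with a recursion on the amount of absorption.

## 1. Introduction

A one-way wave equation computes a wave field by marching once through the medium. Stolk [1] showed that a damped pseudodifferential one-way equation reproduces the singularities travelling in a given cone of directions and suppresses those on turning rays. The question behind such methods is whether the *entire* field can be computed at essentially the cost of one march.

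### Previous results

A problem at wavenumber $k$ in dimension $d$ has $N\gtrsim k^d$ unknowns. Up to logarithms, the general cost bounds known to me are the following.

- Nested dissection [2] costs $k^{3(d-1)}$. The number 3 can be replaced by an exponent of matrix multiplication.
- Conjugate gradients on the normal equations costs $Kk^{d+1}$.

Sweeping preconditioners [3, 4, 5, 6], which descend from one-way equations, often show nearly linear cost in experiments. The rigorous theory controls iteration counts rather than total work.

- Chen and Xiang [7] prove convergence of a sweeping method in a constant medium.
- Galkowski, Gong, Graham, Lafontaine and Spence [8] treat smooth nontrapping media. They assume exact solves on subdomains of fixed size, which still have order $k^d$ unknowns.
- Gander, Graham and Spence [9] show that a shift $k^2\to k^2+ick$ gives bounded iteration counts in star-shaped domains, if the shifted problem can be solved.
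- Two-level Schwarz methods converge in $O(\log k)$ iterations; see Galkowski, Spence and Tournier [10] and the references there. They require solving a coarse Helmholtz problem with at least order $k^d$ unknowns. Xie et al. [11] discuss this obstruction, and their solver for such problems takes about $k$ iterations in experiments.

To my knowledge, no almost linear bound on total work has been proved for general variable media, even smooth nontrapping ones.

### The result

Let $d\ge2$ and let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain. Let $\Sigma$ be closed, with $\partial\Omega\subset\Sigma\subset\overline\Omega$ and
$$\operatorname{vol}\{x:\operatorname{dist}(x,\Sigma)\le t\}\le Ct\qquad(0<t\le1).\tag{1}$$
Any finite union of compact Lipschitz hypersurfaces satisfies (1).

Call a coefficient *piecewise Lipschitz* if it is bounded, locally Lipschitz in $\Omega\setminus\Sigma$, and has gradient at most $C/\operatorname{dist}(x,\Sigma)$. Below, $A,n,\mu,\mu'$ are piecewise Lipschitz, $\operatorname{Re}n\ge c>0$, $\operatorname{Im}n\ge0$, and $a_0>0$. Coefficients may depend on $k$ if the bounds are uniform. We consider four discrete problems.

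**(a) Acoustics, $hp$ finite elements.** The form is
$$\int_\Omega \big(A\nabla u\cdot\nabla\bar v+(V\cdot\nabla u)\bar v-k^2nu\bar v\big)-ik\int_{\partial\Omega}\gamma u\bar v .$$
Here $A$ is complex symmetric, $\operatorname{Im}A\le0$, and $\operatorname{Re}(e^{i\vartheta}A)\ge a_0$ for a fixed $\vartheta$. The field $V$ and the function $\gamma\ge0$ are bounded. Dirichlet conditions may be imposed on part of the boundary. This includes the perfectly matched layers of [8].

The space consists of continuous mapped polynomials of degree $p$ on a quasi-uniform mesh of width $h\asymp1/k$. We take $C_*\log k\le p\le C\log k$, with $C_*$ a large constant. Details are in §7.

**(b) Isotropic elasticity**, with the same spaces and boundary terms. The integrand is $2\mu\,\epsilon(u):\epsilon(\bar v)+\mu'\operatorname{div}u\operatorname{div}\bar v-k^2n\,u\cdot\bar v$, where $\epsilon$ is the symmetric gradient, $\mu\ge a_0$ and $\mu'\ge0$.

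**(c) Acoustics, finite differences.** The $(2d+1)$-point scheme for $-\operatorname{div}(A\nabla u)-k^2nu$.

**(d) Maxwell's equations.** The Yee scheme for $\operatorname{curl}(A\operatorname{curl}u)-k^2nu$, with $d=3$ and $\operatorname{Im}n\le C/k$.

In (c) and (d), $A\ge a_0$ is a real scalar and $c\le(kh)^2\le3a_0/\sup|n|$. Matrix entries between grid points within $O(h)$ of $\Sigma$ may be chosen freely, provided they are $O(h^{-2})$, the stencil stays bounded, and the matrix has nonpositive imaginary part. Here $\operatorname{Im}B=(B-B^*)/2i$.

Let $u_h$ be the discrete solution with source $f$, and put
$$K=\sup_f\ k\|u_h\|_{L^2}/\|f\|_{L^2},$$
with discrete $L^2$ norms in (c) and (d).

We count exact arithmetic operations and evaluations of elementary functions, of the coefficients and of $\operatorname{dist}(\cdot,\Sigma)$. The assembled system is the input. All further setup is counted.

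**Theorem 1.** *In each of (a)–(d), suppose that $k\ge16$, $K<\infty$ and $0<\varepsilon<1$. A deterministic algorithm solves the linear system, for any right-hand side, to relative residual $\varepsilon$ in*
$$(1+K)\,k^d\exp\!\big(C\sqrt{\log k\,\log\log k}\big)\log(2/\varepsilon)$$
*operations. It does not need to know $K$.*

*In (a)–(c), if $\Sigma=\partial\Omega$ and $\operatorname{Im}n\ge c$ in a fixed neighbourhood of $\partial\Omega$, the exponential factor can be replaced by $(\log k)^C$.*

When $K=k^{o(1)}$ the exponent $d$ is optimal, since the output has at least order $k^d$ entries. Here are two such situations.

*Weak attenuation.* If $\operatorname{Im}n\ge c/k$ and $V=0$, taking imaginary parts gives $K\le1/c$ in every geometry. Waves still cross the whole domain.

*No attenuation.* Write $\|u\|_{1,k}=\|\nabla u\|_{L^2}+k\|u\|_{L^2}$, and let $C_{\rm sol}=\sup\|u\|_{1,k}/\|f\|_{L^2}$ for the differential equation. Bernkopf, Chaumont-Frelet and Melenk [12] consider the impedance problem for $d=2,3$, with piecewise analytic coefficients, analytic boundary and disjoint analytic interfaces resolved by the mesh. If $C_{\rm sol}$ is polynomially bounded, they prove $k$-uniform quasi-optimality in $\|\cdot\|_{1,k}$ when $kh/p\le c_1$ and $p\ge c_2\log k$.

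This implies $K\le CC_{\rm sol}$ for large $k$. Theorem 1 therefore computes a quasi-optimal solution of the differential equation, up to any fixed power of $1/k$, in $(1+C_{\rm sol})k^{d+o(1)}$ operations. One has $C_{\rm sol}=O(1)$, for example, under the star-shapedness and monotonicity conditions of [13], which allow jumps.

The theorem has limitations. Strong trapping can make $K$ large. The constants are large, and rounding errors are not analysed.

### The method and its sources

Measure length in wavelengths, so that the domain has size $k$. Add absorption $\lambda$, so that waves travel a distance $1/\lambda$. There are two main steps.

First, at distances much greater than $1/\lambda$ from $\Sigma$, finitely many one-way sweeps approximately invert the damped operator. The only significant errors are commutators, so Lipschitz regularity suffices.

Second, the remaining layer has about $k^{d-1}/\lambda$ unknowns. There we iterate about $m$ times with the solver for absorption $m\lambda$. That solver recurses on a layer $m$ times thinner, so the two factors of $m$ cancel.

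The one-way factorization follows [1]. Stolk [14] proposed preconditioning a damped Helmholtz equation by one-way equations in several directions, with numerical evidence in smooth media. Complex shifts are used in [15, 9], expansions about a shifted operator in [16], and frequency splitting in [17]. The recursion is related in spirit to recursive preconditioning [18] and to the treatment of boundaries in fast stencil algorithms [19].

## 2. A theorem about matrices

Fix a compact convex set $\Theta$ of real parameter vectors and a cube $\Xi=[-b,b]^d$ with $0<b<\pi$. Fix a $D\times D$ matrix $S(\theta,\xi)$ whose entries are polynomials in $\theta$, $\xi$ and $e^{\pm i\xi_l}$.

Call $S$ **admissible** if the following holds at each point of $\Theta\times\Xi$ where $\det S=0$. Near that point there are a scalar $e$ and a projection $\Pi$, rational in the same variables and without poles, such that:

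- $S\Pi=\Pi S=e\Pi$.
- At the point, $e=0$, $\nabla_\xi\operatorname{Re}e\ne0$, and $S+\Pi$ is invertible.
- For real arguments, $-\operatorname{Im}e=v^T\tau(\theta)v$. Here $v(\theta,\xi)$ is a real, real-analytic vector, and $\tau$ is a real symmetric polynomial matrix with $\tau\ge0$ on $\Theta$.

The variable data are numbers $R\ge16$, $P\ge2$, $W\ge1$, finitely many nodes $x_\alpha\in\mathbb R^d$, a map $\theta:\mathbb R^d\to\Theta$, a 1-Lipschitz function $\delta:\mathbb R^d\to[0,R]$, and matrices $B,M$ with $D\times D$ blocks indexed by the nodes. In the applications, $R\asymp k$, $P$ is a power of $\log k$, $W\approx k^{d-1}$, $\delta$ is the rescaled distance to $\Sigma$, and $M$ is the mass matrix.

Put $I_r=\{\alpha:\delta(x_\alpha)\le r\}$. Let $E_\xi$ be the block column with blocks $e^{i\xi\cdot x_\alpha}I$. Unmarked norms are Euclidean. We assume:

**(A1) Geometry.** The nodes and the support of $\delta$ lie in a ball of radius $R$. Each unit ball contains at most $P$ nodes. For $r\ge1$,
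$$\#I_r+\#\{j\in\mathbb Z^d:0<\delta(j)\le r\}\le Wr.$$
Also $|\theta(x)-\theta(y)|\le P/\delta(x)$ whenever $|x-y|\le1$ and $\delta(x)>P$.

**(A2) Locality and passivity.** The blocks of $B$ and $M$ have norm at most $P$ and vanish between nodes more than $P$ apart. The matrix $M$ is Hermitian, $P^{-1}\le M\le P$, and $\operatorname{Im}B\le(P/R)M$.

**(A3) Consistency.** If $\delta(x_\alpha)>P$ and $\xi\in[-\pi,\pi]^d$, then
$$\|(BE_\xi)_\alpha-(ME_\xi)_\alpha S(\theta(x_\alpha),\xi)\|\le P/\delta(x_\alpha).$$

**(A4) No spurious modes.** If $u$ vanishes on $I_P$, then
$$\|u\|^2\le P\Big(\|B^*u\|^2+\int_\Xi\|E_\xi^*Mu\|^2\,d\xi\Big).$$

The input lists the nodes and the lattice points with $\delta>0$, the values of $\delta$ and $\theta$ there, and the nonzero blocks of $B$ and $M$.

**Theorem 2.** *Let $S$ be admissible, assume (A1)–(A4), and let $B$ be invertible. Put $K=R^{-1}\|M^{1/2}B^{-1}M^{1/2}\|$. Given $f$ and $0<\varepsilon<1$, one can compute $u$ with $\|f-Bu\|\le\varepsilon\|f\|$ in*
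$$(1+K)\,P^C\,WR\,\exp\!\big(C\sqrt{\log R\,\log\log R}\big)\log(2/\varepsilon)$$
*operations, where $C$ depends only on $S,\Theta,\Xi$. The exponential can be replaced by $(\log R)^C$ if in addition*

**(A5)** *$-\operatorname{Im}\langle Bu,u\rangle\ge P^{-1}\|u\|^2$ for all $u$ supported in $I_{R/P}$.*

### Conventions

The hypotheses persist when $P$ increases. So we assume that $P\ge\log R$ and that $P$ exceeds a large constant. If $R$ is bounded by a fixed power of $P$, Gaussian elimination proves the theorem. In particular we may assume $P\le R$.

In §§3–6, constants $c,C$ depend only on the fixed data. A quantity is *negligible* if it is $O(P^Ce^{-cP^{3/2}})$. It is then smaller than any fixed power of $1/(PR)$.

We sort nodes and lattice points by $\delta$ and by position, at cost $O(WR\log R)$. Applying $B$ or $M$ to a vector supported in $I_r$ then costs $P^CWr$.

Put $\|u\|_M=\|M^{1/2}u\|$ and $\|f\|_*=\|M^{-1/2}f\|$. For $1/R\le\lambda\le1$ define
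$$B_\lambda=B-i(\lambda+P/R)M.$$
By (A2), $-\operatorname{Im}\langle B_\lambda u,u\rangle\ge\lambda\|u\|_M^2$. Hence
$$\lambda\|Mu\|_*=\lambda\|u\|_M\le\min\big(\|B_\lambda u\|_*,\|B_\lambda^*u\|_*\big).\tag{2}$$

## 3. One-way symbols

We use the Gevrey class of order 2. It contains the analytic functions, is closed under products and composition, and admits partitions of unity built from $e^{-1/t}$; see [20].

A *symbol* is a fixed Gevrey function $a(\theta,\xi,\lambda)$, defined for $\theta$ near $\Theta$ and $\lambda$ near $[0,\lambda_0]$, of one of two kinds. A *periodic* symbol is $2\pi$-periodic in $\xi$. A *band-limited* symbol is supported in $\xi$ in a compact subset of $(-\pi,\pi)^d$. Suppressing $\lambda$, put
$$\check a(\theta,y)=(2\pi)^{-d}\int_{[-\pi,\pi]^d}a(\theta,\xi)e^{iy\cdot\xi}\,d\xi .$$
Repeated integration by parts gives, uniformly in $\theta$ and $\lambda$,
$$|\check a(\theta,y)|+|\nabla_\theta\check a(\theta,y)|\le Ce^{-c|y|^{1/2}}.\tag{3}$$
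This holds for $y\in\mathbb Z^d$ in the periodic case and for all $y\in\mathbb R^d$ in the band-limited case.

**Lemma 3.** *There are $\lambda_0,c_0\in(0,1]$, a real band-limited $\chi(\xi)$ equal to 1 on $\Xi$, and finitely many band-limited matrix symbols $\chi_\nu,q_\nu$ and periodic scalar symbols $z_\nu$ such that, for $\theta\in\Theta$ and $0\le\lambda\le\lambda_0$,*
$$\sum_\nu\chi_\nu=\chi I,\qquad(S-i\lambda)q_\nu=\chi_\nu(1-z_\nu).\tag{4}$$
*Each $z_\nu$ is either zero or has both of the following properties.*

1. *For some coordinate $l$ and sign $\sigma$, the function $e^{i\sigma\xi_l}z_\nu$ does not depend on $\xi_l$.*
2. *$1-|z_\nu|^2=\lambda(c_0+s_0^2)+s^T\tau(\theta)s$, where $s_0$ and the components of $s$ are real periodic symbols and $\tau$ is as in the definition of admissibility.*

*Proof.* We first work near one point of $\Theta\times\Xi$. Let $\beta(\theta,\xi)$ be any Gevrey function supported sufficiently near it, and take $\lambda_0$ small. We construct triples $(\chi_\nu,q_\nu,z_\nu)$ with $\sum\chi_\nu=\beta I$.

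If $S$ is invertible at the point, use $(\beta I,\ \beta(S-i\lambda)^{-1},\ 0)$.

Otherwise, the triple
$$\big(\beta(I-\Pi),\ \beta(S+\Pi-i\lambda)^{-1}(I-\Pi),\ 0\big)$$
handles $\beta(I-\Pi)$, and it remains to handle $\beta\Pi$. Number the coordinates so that $\partial_{\xi_1}\operatorname{Re}e\neq0$ at the point, and let $\sigma$ be its sign. Write $\xi=(\xi_1,\xi')$. The implicit function theorem gives an analytic root $\zeta(\theta,\xi',\lambda)$ of $e(\theta,\zeta,\xi')=i\lambda$. Moreover, $e-i\lambda$ is $\xi_1-\zeta$ times a nonvanishing analytic function.

For real arguments write $\zeta=\zeta_1+i\zeta_2$. Then
$$i\lambda-e(\theta,\zeta_1,\xi')=i\zeta_2w,\qquad w=\int_0^1\partial_{\xi_1}e(\theta,\zeta_1+it\zeta_2,\xi')\,dt.$$
Near the point, $g=\sigma/\operatorname{Re}w$ is positive and real-analytic. Taking imaginary parts gives
$$\sigma\zeta_2=g\,(\lambda+v^T\tau v),\qquad v=v(\theta,\zeta_1,\xi').$$

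Choose a Gevrey cutoff $0\le\psi(\theta,\xi')\le1$, supported where this construction is valid and equal to 1 near the point. We may assume $\psi=1$ on the support of $\beta$. Define, and extend periodically,
$$z=\exp\big(-i\sigma\xi_1+i\sigma\psi^2\zeta-\lambda(1-\psi^2)\big).$$
Property 1 is clear. Where $\psi=1$ we have $z=e^{-i\sigma(\xi_1-\zeta)}$, so $(1-z)/(e-i\lambda)$ is analytic. Thus
$$q=\beta\,\Pi\,\frac{1-z}{e-i\lambda}$$
is a band-limited symbol with $(S-i\lambda)q=\beta\Pi(1-z)$.

For property 2, note that $|z|=e^{-\phi}$, where
$$\phi=\lambda(\psi^2g+1-\psi^2)+\psi^2g\,v^T\tau v .$$
The function $\mathcal E(t)=(1-e^{-2t})/t$ is entire and positive on $\mathbb R$, and $1-|z|^2=\phi\,\mathcal E(\phi)$. For $c_0$ small we can therefore take
$$s=\psi\sqrt{g\,\mathcal E(\phi)}\;v,\qquad s_0=\sqrt{\mathcal E(\phi)(\psi^2g+1-\psi^2)-c_0}.$$

Finally, cover $\Theta\times\Xi$ by finitely many such neighbourhoods and take a subordinate Gevrey partition of unity. Choose $\chi$ so that the partition sums to 1 on $\Theta\times\operatorname{supp}\chi$. Let $\beta$ run through the products of $\chi$ with the members of the partition. ∎

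## 4. Sweeps on a lattice

Let $\tilde\theta:\mathbb Z^d\to\Theta$ be $\eta$-Lipschitz. For periodic and band-limited symbols respectively, define
$$\operatorname{Op}(a)_{j'j}=\check a(\tilde\theta(j),j'-j),\qquad T(a)_{\alpha j}=\check a(\tilde\theta(j),x_\alpha-j).$$
Thus $\operatorname{Op}(a)$ acts on $\ell^2(\mathbb Z^d)$, and $T(a)$ maps lattice vectors to nodal vectors. By (3) and Schur's test, their norms are at most $C$ and $P^C$. Errors below are in operator norm.

**Lemma 4.** *Let $a,a'$ be periodic scalar symbols, let $q$ be band-limited, and let $\kappa$ be a bounded $\eta$-Lipschitz function on $\mathbb Z^d$. Then*
$$\operatorname{Op}(a)\operatorname{Op}(a')=\operatorname{Op}(aa')+O(\eta),\qquad \operatorname{Op}(a)^*=\operatorname{Op}(\bar a)+O(\eta),$$
$$[\kappa,\operatorname{Op}(a)]=O(\eta),\qquad T(q)\operatorname{Op}(a)=T(qa)+O(P^C\eta).$$
*If $\eta\le c\lambda$ with $c$ small, then $\|\operatorname{Op}(z_\nu)\|\le1-c_0\lambda/4$.*

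*Proof.* The $(\alpha,j)$ entry of $T(q)\operatorname{Op}(a)$ is
$$\sum_{j'}\check q(\tilde\theta(j'),x_\alpha-j')\,\check a(\tilde\theta(j),j'-j).$$
If $\tilde\theta(j')$ is replaced by $\tilde\theta(j)$, summing the Fourier series of $a$ gives exactly $T(qa)_{\alpha j}$. By (3), the replacement changes each term by at most
$$C\eta\,|j'-j|\,e^{-c|x_\alpha-j'|^{1/2}}e^{-c|j'-j|^{1/2}}.$$
Schur's test proves the formula for $T$. The same computation with lattice points in place of nodes proves the first formula. The entries of $\operatorname{Op}(a)^*-\operatorname{Op}(\bar a)$ and of the commutator are at most $C\eta|j'-j|e^{-c|j'-j|^{1/2}}$, which proves the other two.

Now let $Z=\operatorname{Op}(z_\nu)$ with $z_\nu\neq0$. These formulas and property 2 give
$$I-Z^*Z=c_0\lambda+\lambda\operatorname{Op}(s_0)^*\operatorname{Op}(s_0)+\operatorname{Op}(s)^*\tau(\tilde\theta)\operatorname{Op}(s)+O(\eta).$$
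The two middle terms are nonnegative. Hence $I-Z^*Z\ge c_0\lambda/2$. ∎

By property 1, $Z$ maps vectors on the plane $j_l=t$ to vectors on the plane $j_l=t+\sigma$. So the equation $w=Zw+g$, restricted to a finite set, is solved by marching from plane to plane. This is our discrete one-way wave equation.

**Computed operators.** A superscript $\flat$ denotes the version of $\operatorname{Op}(z_\nu)$, $T(q_\nu)$ or $T(\chi I)$ that the algorithm uses. We discard kernel entries with $|y|>P^3$, and we keep the exact zeros of $\operatorname{Op}(z_\nu)$ at $y_l\ne\sigma$. The remaining entries are computed by the trapezoidal rule with $\lceil P^4\rceil$ points per direction. By (3) and Poisson summation, the total error is negligible in operator norm.

The symbols are explicit expressions in elementary functions and the simple root $\zeta$. They can be evaluated to accuracy $e^{-P^2}$ in $P^C$ operations, using Newton's method for $\zeta$ and power series at the removable singularity. Each column of a computed operator therefore costs $P^C$ to form and apply.

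## 5. Solving away from the singular set

**Proposition 5.** *Let $Q=P^{C_1}$, where $C_1$ is any sufficiently large constant. For $1/R\le\lambda\le\lambda_0$ and $r\ge1$ there is a linear map $Y$, defined on vectors supported in $I_r\setminus I_{Q/\lambda}$, such that*
$$\|f-B_\lambda Yf\|\le\|f\|/(4P).$$
*The vectors $Yf$, $BYf$ and $MYf$ are supported in $I_{r+Q/\lambda}$. Applying $Y$ costs at most $QWr$.*

*Proof.* Put $\rho=Q/(4\lambda)$. We may assume $4\rho<\min(r,R)$, since otherwise $f=0$. The exponents $C$ in this proof do not depend on $C_1$. We can therefore arrange that $\rho\ge Q/4$ exceeds every power $P^C$ that occurs.

*Step 1: reduction to a band-limited source.* Let $F=T(\chi I)$, which does not depend on $\tilde\theta$. Parseval's identity gives
$$\|F^*My\|^2=(2\pi)^{-d}\int\chi(\xi)^2\|E_\xi^*My\|^2\,d\xi .$$
By (2) and $\lambda\ge1/R$, we have $\|B^*y\|_*\le(2+P)\|B_\lambda^*y\|_*$. Hence, by (A4), the positive semidefinite matrix
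$$G=B_\lambda B_\lambda^*+MF^\flat F^{\flat*}M$$
satisfies $\langle Gy,y\rangle\ge P^{-C}\|y\|^2$ whenever $y$ vanishes on $I_P$. Also $\|G\|\le\Gamma$ for some $\Gamma=P^C$, and $G$ couples only nodes within distance $P^C$.

Set $f_0=f$ and $f_{t+1}=f_t-\Gamma^{-1}Gf_t$. Since $G^2\le\Gamma G$,
$$\|f_{t+1}\|^2\le\|f_t\|^2-\Gamma^{-1}\langle Gf_t,f_t\rangle\le(1-P^{-C})\|f_t\|^2$$
as long as $f_t$ vanishes on $I_P$. In $t_*=P^C$ steps the support moves by less than $\rho/2$, so this condition persists. We reach $\|f_{t_*}\|\le\|f\|/(8P)$.

Put $y=\Gamma^{-1}\sum_{t<t_*}f_t$, $u_0=B_\lambda^*y$ and $g=F^{\flat*}My$. Then
$$f=B_\lambda u_0+MF^\flat g+f_{t_*},\qquad\|g\|\le P^C\|f\|.\tag{5}$$
The lattice vector $g$ is supported where $3\rho\le\delta\le r+\rho$.

*Step 2: localization.* Fix $\theta_*\in\Theta$. On $\mathbb Z^d$ put
$$\tilde\theta=\theta_*+\min\big(1,(\delta/\rho-1)_+\big)(\theta-\theta_*).$$
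This takes values in $\Theta$ and equals $\theta$ where $\delta\ge2\rho$. Applying (A1) to neighbouring lattice points shows that it is $\eta$-Lipschitz with $\eta=CP/\rho$. Since $\eta/\lambda=4CP/Q$ is small, Lemma 4 applies.

Let $\Lambda=\{j\in\mathbb Z^d:2\rho\le\delta(j)\le r+2\rho\}$. Let $0\le\kappa\le1$ be a $\rho^{-1}$-Lipschitz function of $\delta$, supported in $\Lambda$ and equal to 1 where $3\rho\le\delta\le r+\rho$. We claim that for band-limited $q$,
$$B_\lambda T(q)\kappa=MT\big((S-i\lambda)q\big)\kappa+O(P^C/\rho).\tag{6}$$

For $j\in\Lambda$, the $(\alpha,j)$ entry of $BT(q)-MT(Sq)$ is
$$(2\pi)^{-d}\int\big[(BE_\xi)_\alpha-(ME_\xi)_\alpha S(\theta(j),\xi)\big]\,q(\theta(j),\xi)\,e^{-ij\cdot\xi}\,d\xi .$$
If $|x_\alpha-j|\le2P^3$, then $\delta\ge\rho$ on the segment joining these points. The entry is then $O(P^C/\rho)$ by (A1) and (A3). Each row and column has at most $P^C$ such entries.

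The remaining entries of $BT(q)$ and $MT(Sq)$ form negligible operators, by (3) and (A2). The term $(P/R)M$ in $B_\lambda$ contributes $O(P^C/\rho)$ because $\rho\le R$. This proves (6).

*Step 3: the sweeps.* Let $Z_\nu=\operatorname{Op}(z_\nu)$. Solve
$$w_\nu=1_\Lambda Z_\nu^\flat1_\Lambda w_\nu+g$$
by marching. By Lemma 4, $\|w_\nu\|\le C\|g\|/\lambda$. Since $\kappa(I-Z_\nu^\flat)w_\nu=\kappa g=g$, the commutator bound gives
$$(I-Z_\nu)\kappa w_\nu=g+O(\eta\|w_\nu\|).$$

Put $u_\nu=T(q_\nu)^\flat\kappa w_\nu$. By (6), (4) and Lemma 4, each of the following holds up to an error $O(P^C\|w_\nu\|/\rho)$:
$$B_\lambda u_\nu\approx MT\big(\chi_\nu(1-z_\nu)\big)\kappa w_\nu\approx MT(\chi_\nu)(I-Z_\nu)\kappa w_\nu\approx MT(\chi_\nu)g .$$

Define $Yf=u_0+\sum_\nu u_\nu$. Since $\sum_\nu T(\chi_\nu)=F$, equation (5) gives
$$\|f-B_\lambda Yf\|\le\Big(\frac1{8P}+\frac{P^C}{\rho\lambda}\Big)\|f\|.$$
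As $\rho\lambda=Q/4$, this is at most $\|f\|/(4P)$ for $C_1$ large.

Every vector used, including $BYf$ and $MYf$, is supported where $0<\delta\le r+3\rho\le2r$. There are at most $2Wr$ such points, and the work per point is $P^C$. ∎

## 6. Recursion on the absorption

Put
$$L=\Big\lceil\sqrt{\log R/\log\log R}\,\Big\rceil,\qquad m=(\lambda_0R)^{1/L},\qquad H=\lceil4\log R\rceil,\qquad\lambda_l=\lambda_0m^{-l}.$$
Then $2\le m\le R$ and $\lambda_L=1/R$. We measure cost in *units* of $QW$ operations.

**Proposition 6.** *For $0\le l\le L$ and $r\ge1$ there is a linear map $X=X_{l,r}$, defined on vectors supported in $I_r$, such that:*

1. *$\|f-B_{\lambda_l}Xf\|_*\le\|f\|_*/(4m)$;*
2. *$Xf$, $BXf$ and $MXf$ are supported in $I_{r+s_l}$;*
3. *applying $X$ costs at most $C_2Hr+t_l$ units.*

*The constant $C_2$ does not depend on $l$, and*
$$\lambda_ls_l\le(l+1)QH^{2l+1},\qquad\lambda_lt_l\le C(l+1)^2mQH^{2l+3}.\tag{7}$$

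The point is that $m$ appears in (7) only to the first power.

*Proof.* For $l=0$ we have $\operatorname{Re}\langle iB_{\lambda_0}y,y\rangle\ge\lambda_0\|y\|^2/P$ and $\|B_{\lambda_0}\|\le P^C$. Richardson's iteration for $iB_{\lambda_0}$, with step size $P^{-C}$, therefore halves the $\|\cdot\|_*$ norm of the residual in $P^C$ steps. Repeat this $H$ times, and note that $2^{-H}\le1/(4m)$. For $C_1$ large, this gives the claim with $s_0=HQ$ and $t_0=H^2Q$.

Now let $l\ge1$ and $\lambda=\lambda_l$. For $X'=X_{l-1,r'}$ and $y$ supported in $I_{r'}$,
$$y-B_\lambda X'y=(y-B_{m\lambda}X'y)-i(m-1)\lambda MX'y .$$
By (2) and the induction hypothesis,
$$\|y-B_\lambda X'y\|_*\le\Big[\frac1{4m}+\Big(1-\frac1m\Big)\Big(1+\frac1{4m}\Big)\Big]\|y\|_*\le\Big(1-\frac1{2m}\Big)\|y\|_* .\tag{8}$$

We describe one *round*. Split the current residual as $f=f_{\rm near}+f_{\rm far}$, where $f_{\rm near}$ is its restriction to $I_{Q/\lambda}$.

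- Apply Proposition 5 to $f_{\rm far}$. Since $P^{-1}\le M\le P$, the resulting residual has $\|\cdot\|_*$ norm at most $\|f\|_*/4$.
- Starting from $f_{\rm near}$, apply the correction (8) a total of $J=\lfloor mH\rfloor$ times. Use $r'=Q/\lambda+ts_{l-1}$ at step $t=0,\dots,J-1$. We have $\|f_{\rm near}\|_*\le P\|f\|_*$ and $(1-1/(2m))^J\le1/(4P)$. So this residual is also at most $\|f\|_*/4$.

A round thus halves the residual. Put $\Delta=Q/\lambda+Js_{l-1}$. A round enlarges the support from $I_r$ to at most $I_{r+\Delta}$. Every recursive call has $r'\le\Delta$, **whatever the value of $r$**. The cost of a round is therefore at most
$$C(r+\Delta)+J\big((C_2H+C)\Delta+t_{l-1}\big)$$
units, with $C$ independent of $l$ and $C_2$.

Let $X_{l,r}$ consist of $H$ rounds, with $r$ increased by $\Delta$ after each. Property 1 holds, and property 2 holds with $s_l=H\Delta$. The coefficient of $r$ in the total cost is at most $CH$, which fixes $C_2$. Property 3 then holds with $t_l=CmH^2s_l+mH^2t_{l-1}$.

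Since $m\lambda_l=\lambda_{l-1}$, we obtain
$$\lambda_ls_l\le HQ+H^2\lambda_{l-1}s_{l-1},\qquad\lambda_lt_l\le CmH^2\lambda_ls_l+H^2\lambda_{l-1}t_{l-1}.$$
Induction gives (7). ∎

### Proof of Theorem 2

Take $X=X_{L,R}$ and $\lambda=1/R$. This map is defined on all vectors, and
$$\|f-B_\lambda Xf\|_*\le\tfrac12\|f\|_* .\tag{9}$$
By (7), applying it costs at most
$$CQ^2WR\,mL^2H^{2L+3}\le P^CWR\exp\!\big(C\sqrt{\log R\log\log R}\big)$$
operations.

The map $X$ is a fixed sequence of additions and multiplications by scalars that do not depend on $f$. Running this sequence backwards with conjugated scalars applies $X^*$ at the same cost, up to a constant factor. This is the transposition principle [21, Chapter 13].

Let $\lambda'=\lambda+P/R$. Then
$$BB_\lambda^{-1}=I+i\lambda'MB_\lambda^{-1},\qquad B_\lambda B^{-1}=I-i\lambda'MB^{-1}.$$
With respect to $\|\cdot\|_*$, these have norms at most $1+\lambda'/\lambda$ and $1+\lambda'RK$. By (9), $B_\lambda X$ has condition number at most 3 in that norm. So the Euclidean condition number of $BX=(BB_\lambda^{-1})(B_\lambda X)$ satisfies
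$$\operatorname{cond}(BX)\le3P^2(1+\lambda'/\lambda)(1+\lambda'RK)\le P^C(1+K).\tag{10}$$

Apply conjugate gradients to the normal equations of $BXy=f$. The relative residual falls below $\varepsilon$ in $O(\operatorname{cond}(BX)\log(2/\varepsilon))$ steps. Stop when it does, and return $u=Xy$. This proves the first assertion.

Now assume (A5), and take $\lambda=2PQ/R$. As noted in §2, we may assume that $R$ exceeds any fixed power of $P$, so $\lambda\le\lambda_0$. Split $f$ as in a round and treat $f_{\rm far}$ by Proposition 5.

The vector $f_{\rm near}$ is supported in $I_{R/(2P)}$. By (A5), $P^C$ steps of Richardson's iteration for $iB_\lambda$ reduce its residual to $\|f\|_*/4$, and during these steps the support stays in $I_{R/P}$. This gives (9) at cost $P^CWR$, without recursion. The bound (10) still holds, and the second assertion follows. ∎

## 7. Proof of Theorem 1

We may assume $k$ is large. Rescale by $y=kx/\omega$. In (c) and (d) take $\omega=kh$, so that the grid becomes $\mathbb Z^d$. In (a) and (b) take a constant $\omega$ with $\omega^2\sup|n|\le a_0/2$.

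After removing an overall factor, the coefficients $k^2n$, $V$ and $k\gamma$ become $\tilde n=\omega^2n$, $(\omega/k)V$ and $\omega\gamma$. Let $B$ be the rescaled system matrix. Let $M$ be the mass matrix in (a) and (b), and the identity in (c) and (d).

Let $\delta$ be the rescaled distance to $\Sigma$ inside the domain, and zero outside. Let $\theta$ list the real and imaginary parts of $(A,\tilde n)$ or $(\mu,\mu',\tilde n)$. The bounds and sign conditions on the coefficients define a compact convex set $\Theta$. Extend $\theta$ outside the domain by a constant in $\Theta$.

Take $R=Ck$, $P=(\log k)^C$ and $W=P^Ck^{d-1}$. The two definitions of $K$ then agree up to constant factors. Condition (A1) follows from (1), the gradient bound, and the bound on nodes per unit ball given below. It remains to check admissibility and (A2)–(A5).

### The finite element spaces

The mesh is conforming. After rescaling and translation, each element is the image of a reference simplex or cube under a map that is analytic and uniformly bounded on a fixed complex neighbourhood, with uniformly Lipschitz inverse. The parametrizations agree on common faces.

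We use a real nodal basis $\varphi_\alpha$ with $\|\varphi_\alpha\|_\infty\le p^C$. Tensor Gauss–Lobatto nodes have this property. For simplices, see the remark at the end.

Each unit ball contains at most $p^C$ nodes. The Markov and Nikolskii inequalities on the reference element give $\|\nabla\varphi_\alpha\|_\infty\le p^C$ and $p^{-C}\le M\le p^C$. Functions analytic and bounded on the fixed neighbourhood have polynomial approximations with $W^{1,\infty}$ error $O(e^{-cp})$. So, for $C_*$ large, the nodal interpolant $\mathcal I$ satisfies
$$\|e^{i\xi\cdot y}-\mathcal Ie^{i\xi\cdot y}\|_{W^{1,\infty}}\le p^Ce^{-cp}\le k^{-d},\qquad\xi\in[-\pi,\pi]^d.\tag{11}$$

### Cases (a) and (b)

*Admissibility.* Take $\Xi=[-1,1]^d$. In (a), let $S=e=A\xi\cdot\xi-\tilde n$ and $\Pi=1$. At a zero, $\xi\cdot\nabla_\xi\operatorname{Re}e=2\operatorname{Re}\tilde n>0$. Take $v=(\xi,1)$ and $\tau=\operatorname{diag}(-\operatorname{Im}A,\operatorname{Im}\tilde n)$.

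In (b), let
$$S=(\mu|\xi|^2-\tilde n)I+(\mu+\mu')\xi\xi^T.$$
Its eigenvalues are $\mu|\xi|^2-\tilde n$ and $(2\mu+\mu')|\xi|^2-\tilde n$, with projections $I-\xi\xi^T/|\xi|^2$ and $\xi\xi^T/|\xi|^2$. If one eigenvalue vanishes, then $\xi\ne0$ and the other does not vanish. Each is a scalar symbol of the type just treated.

*(A2).* Locality and the size bounds follow from the bounds on the basis. Every term of the form has nonpositive imaginary part, except possibly the one containing $V$. That term is at most
$$Ck^{-1}\|\nabla u_h\|_{L^2}\|u_h\|_{L^2}\le p^Ck^{-1}\|u_h\|_{L^2}^2 .$$

*(A3).* If $\delta(x_\alpha)>P$, then $(BE_\xi)_\alpha$ is the form evaluated on $\mathcal Ie^{i\xi\cdot y}$ and $\varphi_\alpha$, with no boundary term. Remove $\mathcal I$ using (11), drop $V$, and freeze the coefficients at $x_\alpha$. The error is $O(p^C/\delta(x_\alpha))$. Integration by parts now gives $S(\theta(x_\alpha),\xi)\int e^{i\xi\cdot y}\varphi_\alpha$. By (11) again, this equals $(ME_\xi)_\alpha S(\theta(x_\alpha),\xi)$ up to an error of the same size.

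*(A4).* If $u$ vanishes on $I_P$, the corresponding function $u_h$ has compact support in the domain. In (b) take $\vartheta=0$ and use Korn's inequality $2\|\epsilon(u_h)\|_{L^2}^2\ge\|\nabla u_h\|_{L^2}^2$. In both cases,
$$\operatorname{Re}\big(e^{i\vartheta}\langle Bu,u\rangle\big)\ge\frac{a_0}{(2\pi)^d}\int\Big(|\xi|^2-\frac12\Big)|\hat u_h|^2\,d\xi-\frac{p^C}{k}\|u_h\|_{L^2}^2 .$$
Since $|\xi|\ge1$ outside $\Xi$,
$$c\|u_h\|_{L^2}^2\le\|B^*u\|\,\|u\|+C\int_\Xi|\hat u_h|^2\,d\xi .$$
By (11) and Cauchy–Schwarz, $E_\xi^*Mu=\hat u_h(\xi)+O(k^{-d/2}\|u_h\|_{L^2})$. This proves (A4).

### Cases (c) and (d)

Put $s_l=e^{i\xi_l}-1$, so that $|s|^2=\sum_l(2-2\cos\xi_l)$. Choose $b<\pi$ with $2-2\cos b=7/2$. In (d), assign to each lattice point its three forward edges; the discrete curl then has symbol $s\times{}$. The two symbols are
$$S=A|s|^2-\tilde n\qquad\text{and}\qquad S=A(|s|^2I-ss^*)-\tilde nI .$$

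*Admissibility.* In both cases the only eigenvalue that can vanish is $e=A|s|^2-\tilde n$. Its projection is $1$ in (c) and $I-ss^*/|s|^2$ in (d). At a zero in $\Xi$, some $\xi_l$ is nonzero, and then $\partial_{\xi_l}e=2A\sin\xi_l\neq0$. Take $v=1$ and $\tau=\operatorname{Im}\tilde n$.

Condition (A2) holds by assumption. Condition (A3) follows by freezing the coefficients in the stencil.

*(A4).* Let $u$ vanish on $I_P$, and extend it by zero to $\mathbb Z^d$. Then $E_\xi^*u=\hat u(\xi)$. In (c), put $u_T=u$ and $u_L=0$. In (d), split $u=u_T+u_L$ orthogonally in $\ell^2$, with $\hat u_L$ parallel to $s$ and $\hat u_T$ orthogonal to $s$.

Test $B^*u$ against $u_T-u_L$. The curl annihilates $u_L$, and the cross terms containing $\operatorname{Re}\tilde n$ are purely imaginary. Therefore
$$\operatorname{Re}\langle B^*u,u_T-u_L\rangle\ge\frac{a_0}{(2\pi)^d}\int_{[-\pi,\pi]^d}(|s|^2-3)|\hat u_T|^2\,d\xi+c\|u_L\|^2-\frac Ck\|u\|^2 .$$
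We have $|s|^2\ge7/2$ outside $\Xi$, and $\|u_T-u_L\|=\|u\|$. This gives (A4).

### Conclusion

If $\Sigma=\partial\Omega$ and $\operatorname{Im}n\ge c$ near $\partial\Omega$, then vectors supported in $I_{R/P}$ live in the absorbing region. Taking imaginary parts gives (A5). Both assertions of Theorem 1 now follow from Theorem 2. ∎

**Remark (nodes on simplices).** On each face of each dimension, choose Fekete points for the polynomials of degree at most $p$ that vanish on the boundary of that face. Such a polynomial is bounded by the dimension of this space times its largest nodal value.

Write an arbitrary polynomial $u$ on the face as a homogeneous polynomial of degree $p$ in barycentric coordinates, and let $R_l$ set the $l$-th coordinate to zero. Then $w=\prod_l(1-R_l)u$ vanishes on the boundary. By homogeneity, $|u-w|$ is at most $C$ times the maximum of $|u|$ on the boundary. Induction on the dimension of the face bounds $u$ by $p^C$ times its largest nodal value. This gives a conforming nodal basis with the required bound.

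## References

1. C. C. Stolk, *A pseudodifferential equation with damping for one-way wave propagation in inhomogeneous acoustic media*, Wave Motion 40 (2004).
2. A. George, *Nested dissection of a regular finite element mesh*, SIAM J. Numer. Anal. 10 (1973); R. Lipton, D. Rose, R. Tarjan, *Generalized nested dissection*, ibid. 16 (1979).
3. B. Engquist, L. Ying, *Sweeping preconditioner for the Helmholtz equation*, arXiv:1007.4290 and arXiv:1007.4291.
4. C. C. Stolk, *A rapidly converging domain decomposition method for the Helmholtz equation*, J. Comput. Phys. 241 (2013).
5. M. Taus, L. Zepeda-Núñez, R. Hewett, L. Demanet, *L-Sweeps: a scalable, parallel preconditioner for the high-frequency Helmholtz equation*, arXiv:1909.01467.
6. M. Gander, H. Zhang, *A class of iterative solvers for the Helmholtz equation*, SIAM Review 61 (2019).
7. Z. Chen, X. Xiang, *A source transfer domain decomposition method for Helmholtz equations in unbounded domain*, SIAM J. Numer. Anal. 51 (2013).
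8. J. Galkowski, S. Gong, I. Graham, D. Lafontaine, E. Spence, *Convergence of overlapping domain decomposition methods with PML transmission conditions applied to nontrapping Helmholtz problems*, arXiv:2404.02156.
9. M. Gander, I. Graham, E. Spence, *Applying GMRES to the Helmholtz equation with shifted Laplacian preconditioning*, Numer. Math. 131 (2015).
10. J. Galkowski, E. Spence, P.-H. Tournier, *Two-level hybrid Schwarz preconditioners with preasymptotic piecewise-polynomial coarse spaces for the high-frequency Helmholtz equation*, arXiv:2610.11774.
11. Y. Xie, Y. Yu, S. Gong, I. Graham, C.-S. Zhang, *Massively parallel Schwarz methods for the high-frequency Helmholtz equation with O(k) convergence*, arXiv:2611.01075.
12. M. Bernkopf, T. Chaumont-Frelet, J. M. Melenk, *Wavenumber-explicit stability and convergence analysis of hp finite element discretizations of Helmholtz problems in piecewise smooth media*, arXiv:2209.03601.
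13. I. Graham, O. Pembery, E. Spence, *The Helmholtz equation in heterogeneous media: a priori bounds, well-posedness, and resonances*, arXiv:1801.08095.
14. C. C. Stolk, *On the generalization of wavelet diagonal preconditioning to the Helmholtz equation*, arXiv:1010.4764.
15. Y. Erlangga, C. Vuik, C. Oosterlee, *On a class of preconditioners for solving the Helmholtz equation*, Appl. Numer. Math. 50 (2004).
16. S. Cools, W. Vanroose, *On the optimality of shifted Laplacian in the class of expansion preconditioners for the Helmholtz equation*, arXiv:1501.04445.
17. J. M. Melenk, S. Sauter, *Convergence analysis for finite element discretizations of the Helmholtz equation with Dirichlet-to-Neumann boundary conditions*, Math. Comp. 79 (2010).
18. D. Spielman, S.-H. Teng, *Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems*, SIAM J. Matrix Anal. Appl. 35 (2014).
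19. Z. Ahmad, R. Chowdhury, R. Das, P. Ganapathi, A. Gregory, Y. Zhu, *Fast stencil computations using fast Fourier transforms*, SPAA 2021.
20. L. Rodino, *Linear Partial Differential Operators in Gevrey Spaces*, World Scientific, 1993.
21. P. Bürgisser, M. Clausen, M. A. Shokrollahi, *Algebraic Complexity Theory*, Springer, 1997.
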